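\documentclass[a4paper]{amsart}
\usepackage{amssymb, mathrsfs}
\usepackage{parskip}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Gm}{\widehat{\mathbb{G}}_m}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator*{\colim}{colim}

\newtheoremstyle{numfirst}{}{}{\itshape}{}{\bfseries}{}{ }
  {\thmnumber{#2.\hspace{1.5mm}}\thmname{#1}.}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{subsection}
\theoremstyle{numfirst}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\title{Canonical lifts of families of curves of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

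\begin{document}

\begin{abstract}
We construct canonical lifts, over arbitrary $p$-adic bases, for curves of genus $g\geq 2$ with a level
structure of Igusa type. The level structure makes $\mu_p$ act away from finitely many points, and the quotient
has a canonical smooth compactification. This gives a Frobenius lift on the moduli stack, and with it canonical
lifts and Serre--Tate coordinates. The Jacobian need not be ordinary. Every curve carries such a level structure
once $p$ exceeds a bound logarithmic in $g$, and for $p>6g-6$ we obtain a Frobenius lift on a pro-\'etale cover
of the entire moduli stack of curves.
\end{abstract}

\maketitle

\section{}

Let $S$ be an affine scheme on which the prime $p$ is nilpotent, let $W(S)=\colim_n W_n(S)$ be its Witt vector
space, and let $F$ be the Frobenius of $W(S)$. Borger and Gurney~\cite{BG1} showed that ordinary elliptic curves
over $S$ lift canonically to $W(S)$. They deduce this from two facts: the moduli space is $p$-torsion free, and
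dividing by the canonical subgroup is a Frobenius lift on it. They propose that these two facts are what it
should mean for a class of objects to have a theory of canonical lifts.

We give such a theory for curves of genus $g\geq 2$. Recall that a point of the Igusa tower is an elliptic curve
$E$ with an isomorphism $\widehat{E}\to\Gm$. For a curve $C$ we take instead a character
$\chi\colon\widehat{J}\to\Gm$ of the formal group of the Jacobian, and we allow it to be twisted by an \'etale
cover $T\to C$ with group $\bF_p^\times$. It determines a twisted differential form $\omega$ on $C$. We impose an
ordinarity condition on the twist and a tameness condition at the zeros of $\omega$, and we call the result a
\emph{multiplicative curve}. Away from the zeros, $\Gm$ acts on $T$, so one can divide by $\mu_p$. The quotient
map does not extend over the zeros. The main point of the paper is that the quotient \emph{curve} does.

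\begin{theorem*}
Multiplicative curves $\xi$ over $S$ lift to multiplicative curves $\wt{\xi}$ over $W(S)$ in exactly one way
that commutes with base change and for which the tautological isomorphism $\wt{\xi}/\mu_p\cong F^*\wt{\xi}$
modulo $p$ lifts to $W(S)$.

Every smooth projective curve of genus $g\geq 2$ over an algebraically closed field of characteristic $p$
underlies a multiplicative curve, provided that $p>2g-2$ or $(p+1)(g-1)<p^{(p-5)/2}$. If $p>6g-6$, the
multiplicative curves whose form has simple zeros make up a pro-\'etale cover of the whole $p$-adic moduli stack
of curves of genus $g$.
\end{theorem*}

The full statement, which also gives Serre--Tate coordinates, is in section~\ref{sec-statement}. Curves with
supersingular Jacobian are included. For example, when $p=13$ every curve of genus $2\leq g\leq 2041$ is covered.
For the odd primes left out, all of size $O(\log g)$, we prove only that a dense open set of curves is covered
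(\ref{small-primes}). For $p=2$ we make no claim about which curves are covered. Some auxiliary choice is
unavoidable (\ref{choice}).

There are two earlier approaches. One is to lift the Jacobian, which requires it to be ordinary. For $g\geq 4$
the result is in general not a Jacobian, by Dwork--Ogus~\cite{DO} and Oort--Sekiguchi~\cite{OS}. The other, and
the closest work to ours, is Mochizuki's~\cite{M1}. For odd $p$ he constructs a Frobenius lift and canonical
coordinates on an \'etale stack over the moduli of curves, using indigenous bundles. Its image is dense and open,
and he asks in~\cite{M2} whether it is everything. We do not answer that question. Our structure is abelian, and
its ordinarity condition is linear, which is why we can reach every curve. In return, our level structures form a
profinite set where his form a finite one, and we obtain no analogue of his uniformizing Galois representation.
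The extensions of Serre--Tate theory in~\cite{AZ,BG2,BT} concern varieties with trivial canonical bundle.

Several ingredients are borrowed. The passage from a Frobenius lift to canonical lifts, in~\ref{lifts} and
section~\ref{sec-uniqueness}, is the argument of~\cite{BG1}. Ordinary twists come from Raynaud's theta
divisor~\cite{R}. Twisted logarithmic forms are familiar as deformation data~\cite{We}, and Hoshi~\cite{Ho} used
them to describe Mochizuki's bundles in characteristic $3$. Section~\ref{sec-coordinates} is modelled on period
coordinates for translation surfaces~\cite{V}; in genus one, compare Howe's action of $\Gm$ on the Igusa
tower~\cite{Howe}.

\section{Background on Witt vectors}
\label{sec-witt}

Base schemes are affine and have $p$ nilpotent unless we say otherwise. An object over a colimit of such schemes,
such as $W(S)$ or a $p$-adic formal scheme, is a compatible system of objects over the terms. So constructions
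that commute with base change extend to all these bases, as explained in~\cite[\S 2]{BG1}. We use three facts,
for which see~\cite[\S 3]{BG1}, \cite{J} and \cite[Appendix]{LZ}.

\begin{enumerate}
\item[(W1)] Let $A$ be a $p$-torsion-free ring with a Frobenius lift. Every ring map $A\to R$ has a Frobenius
equivariant lift $A\to W(R)$, functorial in $A$ and $R$. It is the only equivariant lift if $R$ is $p$-torsion
free or is a perfect $\bF_p$-algebra.
\item[(W2)] The functors $W_n$ preserve \'etale maps, \'etale covers, and base change of \'etale maps.
\item[(W3)] The prime $p$ is nilpotent on $W_n(S)$. Since $V(a)V(b)=pV(ab)$, it follows that $S\to W_n(S)$ is a
nilpotent thickening.
\end{enumerate}

\section{Background on cocycles and characters}

\subsection{Cocycles}
\label{cocycles}
Let $X$ be a smooth curve over $S=\Spec R$, not necessarily proper. Let $(X\times X)^\wedge$ be the formal
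completion of $X\times_S X$ along the diagonal, and let $I$ be the ideal of the diagonal. A \emph{cocycle} on $X$
is a map $q\colon(X\times X)^\wedge\to\Gm$ with
$$
q(x,y)\,q(y,z)=q(x,z).
$$
Its \emph{form} $\omega$ is the class of $q-1$ in $I/I^2=\Omega_{X/S}$. Since $p$ is nilpotent, $\Gm$ is a
$\bZ_p$-module containing $\mu_p$. In particular $q^a$ makes sense for $a\in\bZ_p$.

Let $z$ be a section of $X$, with ideal $I_z$, and put $f=q(z,\cdot)$. On the completion of $X$ along $z$ we have
$q(x,y)=f(y)/f(x)$ and $\omega=df/f$. We say that $q$ is \emph{tame of index $e$} along $z$ if $p\nmid e$ and
$f-1$ generates $I_z^e$. In that case, \'etale locally on $S$, there is a formal parameter $x$ with $f=1+x^e$.

Over a field, a zero of $\omega$ of order $m<p$ is always tame of index $m+1$. Indeed, the coefficients of $f$ in
degrees $1,\dots,m$ vanish, and $m+1$ times the next one does not.

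Let $U\subset X$ be an open set on which $\omega$ is nowhere zero. There $q-1$ generates $I$, so
$(x,y)\mapsto(x,q(x,y))$ is an isomorphism $(U\times U)^\wedge\to U\times\Gm$. We can therefore define $t\cdot x$
by $q(x,t\cdot x)=t$. By the cocycle identity, this is a free action of $\Gm$ on $U$, and it preserves $q$.

An \emph{additive cocycle} with values in an $R$-module $M$ is a section $a$ of
$\varprojlim_n (I/I^n)\otimes_R M$ with $a(x,y)+a(y,z)=a(x,z)$. Its form is its image in $\Omega_{X/S}\otimes M$.
For example, a function $b$ gives the additive cocycle $\delta b=b(y)-b(x)$, with form $db$.

\begin{lemma}
\label{additive}
Suppose $pR=0$. The form of an additive cocycle $a$ is killed by the relative Cartier operator. If the form is
zero, then $a$ is the pull-back of a unique additive cocycle on $X^{(p)}$.
\end{lemma}

\begin{proof}
In an \'etale coordinate, write $a=\sum_{j\geq1} a_j(x)(y-x)^j$. Differentiating the cocycle identity gives
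$\partial_y a=a_1(y)$ and $\partial_x a=-a_1(x)$. Since $\partial_y^p=0$, we get $\partial^{p-1}a_1=0$, which is
the first claim. If $a_1=0$, then $a_j=0$ for $p\nmid j$ and $\partial a_j=0$ for all $j$. So $a$ comes from
$(X^{(p)}\times X^{(p)})^\wedge$. Pull-back along the relative Frobenius is injective, which gives both the
uniqueness and the cocycle identity.
\end{proof}

\subsection{Twisted curves}
\label{twisted}
Let $\Gamma\cong\bF_p^\times$ be the group of $(p-1)$-st roots of unity in $\bZ_p$. A \emph{twisted curve} over
$S$ is a $\Gamma$-torsor $\pi\colon T\to C$, where $C$ is a smooth proper curve with geometrically connected
fibers of genus $g\geq2$. We allow $T$ to be disconnected. If $\Gamma$ acts by pull-back on a $\bZ_p$-module $M$,
let $M^+$ be the direct summand on which each $\gamma^*$ is multiplication by $\gamma$. Then
$\eta=(\pi_*\sO_T)^+$ is a line bundle of order dividing $p-1$, and
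$H^0(T,\Omega)^+=H^0(C,\Omega\otimes\eta)$.

We call $T$ \emph{ordinary} if, on every geometric fiber, the Cartier operator is bijective on
$H^0(T,\Omega)^+$. For the trivial torsor this says that $C$ is ordinary, but in general it does not imply that.
Let $B_T$ be the sheaf of locally exact forms on a geometric fiber. Then $H^0(B_T)^+$ is the kernel of the
Cartier operator on $H^0(\Omega_T)^+$, and it is also the kernel of Frobenius on $H^1(\sO_T)^+$. So Frobenius is
bijective on $H^1(\sO_T)^+$ when $T$ is ordinary.

\subsection{Characters}
\label{characters}
Let $T$ be ordinary, put $J=\Pic^0_{T/S}$, and let $\widehat{J}_+$ be the summand of its formal group on which
$\gamma_*=\gamma$. The cotangent space of $\widehat{J}_+$ is $H^0(T,\Omega)^+$, and Verschiebung acts on it
through the Cartier operator. So $\widehat{J}_+$ is of multiplicative type on each fiber. It is then a
$p$-divisible group of multiplicative type over $S$, by~\cite[II.4.9]{Me} applied to the corresponding summand of
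$J[p^\infty]$.

A \emph{character} of $T$ is a homomorphism $\chi\colon\widehat{J}_+\to\Gm$, which we extend trivially to the
other summands. Characters form a lisse $\bZ_p$-sheaf $\mathbb{X}$ on $S$, so they lift uniquely along nilpotent
thickenings. The map $\chi\mapsto\chi^*(dt/t)$ induces an isomorphism
\begin{equation}
\label{eq-HT}
\mathbb{X}\otimes_{\bZ_p}\sO_S\cong H^0(T,\Omega)^+ .
\end{equation}
We call $\chi$ \emph{primitive} if it is nonzero in every fiber of $\mathbb{X}/p\mathbb{X}$. A character defines
a cocycle on $T$,
$$
q(x,y)=\chi(\sO(y-x)),
$$
whose form is the image of $\chi$ under~\eqref{eq-HT}. This cocycle is \emph{equivariant}, meaning that
$\gamma^*q=q^\gamma$ for $\gamma\in\Gamma$.

\begin{lemma}
\label{rigidity}
Two equivariant cocycles on an ordinary twisted curve are equal if they agree modulo a nilpotent ideal
$\mathfrak a$ of $R$.
\end{lemma}

\begin{proof}
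We may assume $\mathfrak a^2=p\mathfrak a=0$. The ratio of the two cocycles is then $1+a$, where $a$ is an
additive cocycle with values in $\mathfrak a$ on the reduction $T_0$ of $T$ modulo $(p,\mathfrak a)$, and
$\gamma^*a=\gamma a$. The form of $a$ lies in $H^0(T_0,\Omega)^+\otimes\mathfrak a$, where the relative Cartier
operator is injective. By lemma~\ref{additive}, the form vanishes and $a$ comes from $T_0^{(p)}$. This twisted
curve is again ordinary, so we can repeat the argument. Thus $a$ vanishes modulo $I^{p^n}$ for all $n$.
\end{proof}

\section{Statement of the theorem}
\label{sec-statement}

A \emph{type} is a sequence $(e_1,\dots,e_r)$ of positive integers prime to $p$ with $\sum(e_i-1)=2g-2$. For odd
$p$, we call $(2,\dots,2)$ the \emph{principal} type. A \emph{multiplicative curve} of a given type over $S$ is a
tuple
$$
\xi=(T\to C,\ z_1,\dots,z_r,\ \chi).
$$
Here $T\to C$ is an ordinary twisted curve, the $z_i$ are disjoint sections of $C$, and $\chi$ is a primitive
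character whose cocycle is tame of index $e_i$ along the \'etale-local sections of $T$ over $z_i$. We write
$Z=\sum z_i$ and $E=\sum e_iz_i$. By counting degrees, the section $\omega$ of $\Omega_C\otimes\eta$ has divisor
exactly $E-Z$. So $\Gm$ acts on $U=T\smallsetminus\pi^{-1}(Z)$. Let $\sM$ be the stack of multiplicative curves
of the given type.

\begin{theorem*}
\begin{enumerate}
\item There is a morphism $\psi\colon\sM\to\sM$, written $\xi\mapsto\xi/\mu_p$, which replaces $U$ by $U/\mu_p$.
Modulo $p$ there is a canonical isomorphism $\iota\colon\xi/\mu_p\cong\xi^{(p)}$.
\item Multiplicative curves $\xi$ over $S$ have lifts $\wt{\xi}$ over $W(S)$, compatible with base change, such
that $\iota$ lifts to an isomorphism $\wt{\xi}/\mu_p\cong F^*\wt{\xi}$. This system of lifts is unique up to
unique isomorphism.
\item Let $\xi$ be defined over an algebraically closed field $k$. Then $\Lambda=H^1_c(U,\bZ_p)^+$ is free of
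rank $g+r-1$, and the formal deformation space of $\xi$ over $W(k)$ is canonically the torus
$\Lambda\otimes\Gm$. The origin is $\wt{\xi}$, and $\psi$ is the $p$-th power map.
\item Every curve of genus $g$ over $k$ underlies a multiplicative curve of some type if $p>2g-2$ or
$(p+1)(g-1)<p^{(p-5)/2}$. It underlies one of principal type if $p>6g-6$.
\end{enumerate}
\end{theorem*}

We call $\wt{\xi}$ the \emph{canonical lift} of $\xi$. Multiplicative curves have no infinitesimal automorphisms,
so the lift of $\iota$ in (2) is unique. Over a perfect or $p$-torsion-free base, its existence characterizes the
lift of an individual $\xi$; see~\ref{pointwise}.

For the principal type, tameness just says that the $z_i$ are the zeros of $\omega$ and that these are simple. So
$\sM$ is then pro-\'etale over the moduli stack of curves, and (3) describes the full deformation space of $C$,
which has dimension $3g-3$. By (4), if $p>6g-6$, every family of curves becomes a multiplicative curve over a
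pro-\'etale cover of its base.

\section{Existence}

We first construct $\psi$, then show that $\sM$ is $p$-torsion free, and then apply (W1). In
\ref{open-quotient}--\ref{filling}, $X$ is any smooth curve over $R$, and $q$ is a cocycle on $X$ that is tame
along finitely many disjoint sections and whose form has no zero on their complement $U$.

\subsection{The quotient away from the marked points}
\label{open-quotient}
Let $U'=U/\mu_p$. It has the same underlying space as $U$, and $U\to U'$ is a $\mu_p$-torsor. Since $\mu_p$ is
diagonalizable, $\sO_{U'}$ is a direct summand of $\sO_U$. So it is flat over $R$, and its formation commutes
with base change. Modulo $p$, the orbit relation is cut out by $q^p-1=(q-1)^p$, which generates $I^p$. This is the
equivalence relation of the relative Frobenius, and hence $U'=U^{(p)}$ modulo $p$.

The function $q^p$ is invariant under $\mu_p\times\mu_p$. It therefore descends to a cocycle $q'$ on $U'$, and
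$q'$ reduces to the Frobenius twist $q^{(p)}$.

\subsection{The quotient of a punctured disc}
\label{disc}
Let $z$ be one of the sections, of index $e$. Working \'etale locally on $S$, choose $x$ with $f=1+x^e$. Taylor
expansion,
$$
R(\!(x)\!)\longrightarrow R(\!(x)\!)[\![y-x]\!]=R(\!(x)\!)[\![t-1]\!],\qquad t=f(y)/f(x),
$$
extends the action of $\Gm$ from functions on $U$ to Laurent series. It sends $f$ to $tf$. Put
\begin{equation}
\label{eq-xprime}
x'=x^p\Big(1+\sum_{j=1}^{p-1}\binom{p}{j}x^{-ej}\Big)^{1/e}\in R(\!(x)\!).
\end{equation}
The root is the one congruent to $1$ modulo $p$. It exists and is unique because $p$ is nilpotent and $e$ is
invertible. We have $(x')^e=f^p-1$. So the transform of $x'$ under $\mu_p$ is an $e$-th root of the same unit,
congruent to $x'$ modulo nilpotents. It follows that $x'$ is invariant.

We claim that
\begin{equation}
\label{eq-invariants}
R(\!(x)\!)^{\mu_p}=R(\!(x')\!).
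\end{equation}
The powers of $x'$ tend to zero $x$-adically, because $x'/x^p-1$ is nilpotent. So there is a map from the right
side to the left. Filter by powers of $p$, and put $M=p^jR/p^{j+1}R$. The invariants of $\mu_p$ on $M(\!(x)\!)$
are the kernel of the derivation $f\,d/df$, which is a unit multiple of $d/dx$. They are therefore
$M(\!(x^p)\!)$, and the map is bijective on graded pieces. As taking invariants is exact, the claim follows.

The subring $R[\![x']\!]$ does not depend on the choice of $x$, and it does not change if $q$ is replaced by
$q^a$ with $a\in\bZ_p^\times$. Indeed, let $x''$ be the element~\eqref{eq-xprime} obtained after such a change.
Then $x''/x'$ is an $e$-th root of the unit $(f^{pa}-1)/(f^p-1)$ of $R[\![x']\!]$. Modulo $p$ it lies in
$(R/p)[\![x^p]\!]$. Since $e$-th roots of units lift uniquely, it is a unit of $R[\![x']\!]$.

\subsection{Filling in the marked points}
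\label{filling}
Let $j\colon U\to X$ be the inclusion. Define $\sO_{X'}$ to be the sheaf of functions on $U'$ whose expansion at
each section lies in $R[\![x']\!]$. In other words, it is the kernel of
\begin{equation}
\label{eq-polar}
j_*\sO_{U'}\longrightarrow\bigoplus_z z_*\big(\sO_S(\!(x')\!)/\sO_S[\![x']\!]\big).
\end{equation}
Modulo $p$, this map takes polar parts on $X^{(p)}$. So it is surjective modulo $p$, and hence surjective. Its
source and target are flat over $R$. Therefore $\sO_{X'}$ is a flat $R$-algebra with reduction $\sO_{X^{(p)}}$.

It follows that $X'$ is a flat deformation of $X^{(p)}$. So it is a smooth curve, and it is proper if $X$ is. It
has sections $z'$ given by $x'=0$. Its completion along $z'$ is $R[\![x']\!]$, and its formation commutes with
base change; by flatness, both statements can be checked modulo $p$. By~\ref{disc}, the construction does not
depend on choices, so it descends along the \'etale covers of $S$ that we used. It is \'etale local on $X$, and it
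is functorial for isomorphisms carrying $q$ to some $q^a$ with $a\in\bZ_p^\times$.

Put $f'=f^p=1+(x')^e$. Then the Laurent expansion of $q'$ at $z'$ is $f'(y')/f'(x')$. To see this, apply the map
$R(\!(x')\!)[\![y'-x']\!]\to R(\!(x)\!)[\![y-x]\!]$. It is injective, being so on $p$-adic graded pieces, and it
turns the claim into $q^p=f(y)^p/f(x)^p$. So $q'$ has no poles. It extends to a cocycle on $X'$, tame of index
$e$ along $z'$.

\subsection{The Frobenius lift}
Now apply this to $X=T$ for a multiplicative curve $\xi$. By functoriality $\Gamma$ acts on $T'$, and the action
is free because it is free modulo $p$. So $T'\to C'=T'/\Gamma$ is a twisted curve. It is ordinary, since it lifts
$T^{(p)}$. Let $\chi'$ be the unique character lifting $\chi^{(p)}$. Its cocycle agrees with $q'$ modulo $p$, and
both are equivariant, so they are equal by lemma~\ref{rigidity}. Hence
$$
\xi/\mu_p=(T'\to C',\ z_1',\dots,z_r',\ \chi')
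$$
is a multiplicative curve of the same type, and it reduces to $\xi^{(p)}$. This proves part (1).

\begin{proposition}
\label{tangent}
Let $\xi$ be a multiplicative curve over an algebraically closed field $k$. Its space of deformations over
$k[\varepsilon]$ has dimension at most $g+r-1$.
\end{proposition}

\begin{proof}
Since $T$ and $\chi$ deform uniquely along with $C$, the space embeds in $H^1(C,\Omega^{-1}(-Z))$. Contraction
with $\omega$ identifies this with $H^1(C,\eta(-E))$. Choose $n$ with $p^n\geq e_i$ for all $i$. We will show
that every deformation lies in the image of the $p^n$-th power map
$$
H^1(C,\eta(-Z))\longrightarrow H^1(C,\eta(-E)).
$$
This suffices, as the source has dimension $g+r-1$.

Cover $C$ by two affine open sets, with preimages $V_1,V_2$ in $T$. Trivialize the deformation of
$(T\to C,Z)$ over each. The gluing is a vector field, whose contraction with $\omega$ is a section $h$ of
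$\eta(-E)$ on the overlap. On $V_\alpha$ the deformed cocycle is $q\cdot(1+\varepsilon a_\alpha)$, where
$a_\alpha$ is an additive cocycle with $\gamma^*a_\alpha=\gamma a_\alpha$. With a suitable sign convention,
$a_1-a_2=\delta h$. Tameness says that $a_\alpha(z,\cdot)\in\fm_z^{e_i}$ for each point $z\in V_\alpha$ over
$z_i$.

On an affine curve, a form killed by the Cartier operator is exact. So $n$ applications of lemma~\ref{additive}
give a function $b_\alpha$ on $V_\alpha$ with
$$
a_\alpha\equiv\delta b_\alpha \bmod I^{p^n}.
$$
By projecting, we may take $b_\alpha\in\sO(V_\alpha)^+$. By subtracting the $p^n$-th power of another element of
$\sO(V_\alpha)^+$, we may also arrange that $b_\alpha$ vanishes over $Z$. Then
$b_\alpha\equiv a_\alpha(z,\cdot) \bmod \fm_z^{p^n}$, so $b_\alpha$ is a section of $\eta(-E)$.

Thus $h$ is cohomologous to $h'=h-b_1+b_2$, and $\delta h'\in I^{p^n}$. This means that the divided derivatives
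of $h'$ of orders $1,\dots,p^n-1$ vanish. So $h'=u^{p^n}$, and $u$ is necessarily a section of $\eta(-Z)$.
\end{proof}

\subsection{The moduli stack is $p$-torsion free}
\label{flat}
Let $\sN$ be the stack of ordinary twisted curves with $r$ disjoint sections. It is \'etale over the $p$-adic
moduli stack of $r$-pointed curves and has finite diagonal. In particular it is smooth of relative dimension
$3g-3+r$. Primitive characters are parametrized by an inverse limit of finite \'etale covers of $\sN$, with
surjective transition maps.

Inside this limit, $\sM$ is the closed locus on which $q(z,\cdot)\equiv1 \bmod I_z^{e_i}$ for $z$ over $z_i$.
Indeed, these congruences make $\omega$ vanish to order at least $e_i-1$ at $z_i$. Counting degrees gives
equality on each fiber, so $q(z,\cdot)-1$ generates $I_z^{e_i}$. By equivariance it is enough to impose the
congruence at one $z$ over each $z_i$. So locally $\sM$ is cut out by $\sum(e_i-1)=2g-2$ equations.

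Call $Y\to\sM$ a \emph{chart} if it is the base change of an \'etale map from an affine formal scheme to $\sN$.
Charts are affine, they cover $\sM$, and they are closed under finite disjoint unions and fiber products over
$\sM$.

Modulo $p^m$, the $2g-2$ equations are defined at some finite level of the tower. By
proposition~\ref{tangent}, their differentials are linearly independent at each of their common zeros. So they cut
out a smooth $\bZ/p^m$-scheme at that level and at all higher ones. Passing to the limit, we see that every chart
is flat over $\bZ/p^m$ modulo $p^m$. Therefore every chart is $\Spf A$, with $A$ $p$-adically complete and
$p$-torsion free.

\subsection{The canonical lifts}
\label{lifts}
Let $Y\to\sM$ be a chart. Through $\iota$, the Frobenius of $Y$ modulo $p$ lies over $\psi$. Since $Y\to\sM$ is
representable and \'etale, it has a unique lift $\psi_Y\colon Y\to Y$ lying over $\psi$. By uniqueness, these
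lifts commute with all morphisms of charts. By (W1) and~\ref{flat}, each map $S\to Y$ therefore extends to an
equivariant map $W(S)\to Y$, functorially in $S$ and $Y$.

Given $\xi$ over $S$, choose an \'etale cover $S'\to S$ over which $\xi$ factors through a chart $Y$. We obtain a
morphism of groupoids
$$
(S'\times_SS'\rightrightarrows S')\longrightarrow(Y\times_{\sM}Y\rightrightarrows Y).
$$
By functoriality it extends to the Witt vectors of the source. By (W2), the result is an object of $\sM$ over
$W(S')$ with a descent datum for the \'etale cover $W(S')\to W(S)$. Let $\wt{\xi}$ be the descended object.

Two choices of $(S',Y)$ are compared by taking their disjoint union. So $\wt{\xi}$ is independent of the choice
and commutes with base change. Equivariance gives an isomorphism $\wt{\xi}/\mu_p\cong F^*\wt{\xi}$ lifting $\iota$
over $W(S')$. It is unique, so it descends. This proves existence in part (2).

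\section{Uniqueness}
\label{sec-uniqueness}

\begin{proposition}
\label{pointwise}
Let $R$ be a $p$-adically complete ring that is either $p$-torsion free or a perfect $\bF_p$-algebra, and let
$\xi$ be a multiplicative curve over $S=\Spf R$. Let $\zeta$ be a lift of $\xi$ to $W(S)$ for which $\iota$ lifts
to an isomorphism $\zeta/\mu_p\cong F^*\zeta$. Then there is a unique isomorphism $\zeta\cong\wt{\xi}$ restricting
to the identity on $\xi$.
\end{proposition}

\begin{proof}
By (W3), there is at most one such isomorphism. So the question is \'etale local on $S$. The hypothesis on $R$
passes to ($p$-adically completed) \'etale extensions, so we may assume that $\xi$ comes from a map
$c\colon S\to Y=\Spf A$ to a chart.

By (W3) again, $c$ extends uniquely to a map $c'\colon W(S)\to Y$ lying over $\zeta$. The maps $\psi_Y\circ c'$
and $c'\circ F$ agree modulo $p$. By hypothesis, the resulting identification of their images in $\sM$ lifts to
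$W(S)$. Since $Y\to\sM$ is \'etale, the two maps are equal. So $c'$ is given by an equivariant map $A\to W(R)$
lifting $A\to R$. By (W1) it is the map used in~\ref{lifts}.
\end{proof}

\subsection{Uniqueness of the system of lifts}
Suppose we are given a second system as in part (2). By proposition~\ref{pointwise}, it agrees with ours on the
universal object over each chart. By base change, the two agree \'etale locally on every object. The local
isomorphisms restrict to the identity on $\xi$, so they are unique. They therefore glue and commute with base
change. This completes the proof of part (2).

\section{Coordinates}
\label{sec-coordinates}

Let $\xi$ be defined over an algebraically closed field $k$. We obtain all its deformations by regluing the
canonical lift with the action of $\Gm$.

\subsection{The lattice}
Write $j\colon U\to T$ for the inclusion, and consider the Artin--Schreier sequence
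$$
0\longrightarrow j_!\bF_p\longrightarrow\sO_T(-\pi^{-1}Z)\longrightarrow\sO_T(-\pi^{-1}Z)\longrightarrow0.
$$
Every component of $T$ meets $\pi^{-1}Z$, so the cohomology of $j_!\bF_p$ is concentrated in degree $1$. Hence
$\Lambda$ is free, and $H^1(T,j_!G)^+=\Lambda\otimes G$ for every abelian group $G$ killed by a power of $p$.

Frobenius is bijective on $H^1(\sO_T)^+$ by~\ref{twisted}, and it is bijective on functions on $\pi^{-1}Z$. So it
is bijective on $H^1(C,\eta(-Z))$, and the natural map
\begin{equation}
\label{eq-AS}
\Lambda\otimes k\longrightarrow H^1(C,\eta(-Z))
\end{equation}
is an isomorphism. In particular $\Lambda$ has rank $g+r-1$.

\subsection{Regluing}
Let $R$ be an Artinian local $W(k)$-algebra with residue field $k$, and put $G=\Gm(R)$. A section of $j_!G$ on an
\'etale $T$-scheme is a locally constant $G$-valued function which equals $1$ on the components meeting
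$\pi^{-1}Z$. The other components lie over $U$, where $\Gm$ acts. So $j_!G$ acts, \'etale locally, on the curve
$\wt{T}_R$. It acts by automorphisms that are trivial on the closed fiber and preserve the sections and the
cocycle. A section $t$ commutes with $\Gamma$ exactly when $\gamma^*t=t^\gamma$.

We can therefore twist $\wt{\xi}_R$ by any class
$$
t\in H^1(C,(\pi_*j_!G)^+)=\Lambda\otimes\Gm(R).
$$
The result is a deformation of $(T\to C,Z)$ with a tame equivariant cocycle. By lemma~\ref{rigidity}, this is the
cocycle of the unique lift of $\chi$. So we have a deformation $\wt{\xi}_t$ of $\xi$, and a morphism
\begin{equation}
\label{eq-ST}
\Lambda\otimes\Gm\longrightarrow\Def(\xi),\qquad t\mapsto\wt{\xi}_t.
\end{equation}

By~\ref{flat}, both sides are formally smooth of relative dimension $g+r-1$ over $W(k)$. The element
$1+\varepsilon\lambda$ acts by the vector field whose contraction with $\omega$ is $\lambda$. So the derivative
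of~\eqref{eq-ST}, followed by the map $H^1(\eta(-E))\to H^1(\eta(-Z))$, is the isomorphism~\eqref{eq-AS}. Thus
the derivative is injective, and~\eqref{eq-ST} is an isomorphism.

Finally, $\xi$ and $\xi^{(p)}$ have the same lattice, and the canonical lift of $\xi^{(p)}$ is
$F^*\wt{\xi}\cong\wt{\xi}/\mu_p$. The construction in~\ref{filling} is \'etale local, and it turns the
automorphism $t$ of $U$ into the automorphism $t^p$ of $U'$. Hence
$\wt{\xi}_t/\mu_p=(\wt{\xi}/\mu_p)_{t^p}$. This proves part (3).

\section{Every curve occurs}

Let $C$ be a curve of genus $g\geq2$ over an algebraically closed field $k$ of odd characteristic $p$. (Each
hypothesis in part (4) forces $p$ to be odd.) Put $N=p-1$ and $P=\Pic^0(C)$, and let $\Theta$ be a theta divisor
on $P$. Every $\eta\in P[N]$ comes from a twisted curve $T\to C$. Let $\Sigma\subset P[N]$ be the set of $\eta$
for which $T$ is ordinary. We first show that $\Sigma$ is large, and then we count characters with bad zeros.

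\begin{lemma}
\label{ordinary-twists}
We have $|\Sigma|\geq N^g$. If $g=2$, then also $|\Sigma|\geq N^4-2N^3$.
\end{lemma}

\begin{proof}
Let $B$ be the sheaf of locally exact forms on $C$, viewed as a vector bundle on $C^{(p)}$. Raynaud proved that
the set of $\eta\in P$ with $H^0(B\otimes\eta^{(p)})\neq0$ is the support of an effective divisor $D$
algebraically equivalent to $N\Theta$ \cite[\S 4.1]{R}. Since $T\to C$ is \'etale, we have
$H^0(B_T)^+=H^0(B\otimes\eta^{(p)})$. So $\Sigma=P[N]\smallsetminus D$.

The bundle $\sO(D)$ is the $N$-th power of a principal polarization, and $N\geq2$, so it is globally generated.
Its theta group lies over $P[N]$ and acts irreducibly on $H^0(\sO(D))$, which has dimension $N^g$
\cite[\S 1]{Mu}. So the translates by $P[N]$ of the section defining $D$ span this space. One of them must be
nonzero at the origin, and therefore $\Sigma$ is nonempty.

On $P[N]$, these translated sections are supported on the translates of $\Sigma$. Choose them one at a time, each
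nonzero at some point where all earlier ones vanish, until the supports cover $P[N]$. This produces at least
$N^{2g}/|\Sigma|$ linearly independent sections. Hence $N^{2g}/|\Sigma|\leq N^g$.

Now let $g=2$. The divisor $[N]_*D$ is numerically equivalent to $N^3\Theta$, and its multiplicity at the origin
is at least $|P[N]\cap D|$. Infinitely many translates of $\Theta$ pass through the origin, so one of them is not
a component of $[N]_*D$. Intersecting with it gives $|P[N]\cap D|\leq2N^3$.
\end{proof}

\subsection{Counting forms with a multiple zero}
Fix $\eta\in\Sigma$, and put $L=\Omega\otimes\eta$ and $H=H^0(C,L)$. The dimension $w$ of $H$ is $g$ if $\eta$ is
trivial and $g-1$ otherwise. By~\eqref{eq-HT}, the forms of characters make up an $\bF_p$-structure $H_0\subset H$.
Its nonzero elements are the forms of the primitive characters.

Let $m\geq2$. Write $\rho$ for the generic value, and $c$ for the least value, of the codimension of
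$H^0(L(-mz))$ in $H$ as $z$ runs over $C$. We claim that the number of nonzero elements of $H_0$ with a zero of
order at least $m$ is at most
\begin{equation}
\label{eq-count}
m(m+1)(g-1)\,p^{\,w-\min(\rho-1,\,c)}.
\end{equation}

Consider the map from $H\otimes\sO_C$ to the bundle of principal parts of $L$ of order $m-1$. That bundle is an
iterated extension of the line bundles $L\otimes\Omega^{j}$ for $0\leq j<m$. These have positive degrees, with sum
$m(m+1)(g-1)$. Let $d$ be the degree of the image of the map, and let $\tau$ be the number of points where its
rank is less than $\rho$. The saturation of the image has degree at least $d+\tau$, so
$d+\tau\leq m(m+1)(g-1)$.

Each of the $\tau$ special points contributes a linear subspace of $H$ of codimension at least $c$. At the other
points, $H^0(L(-mz))$ is the fiber of the kernel, which is a subbundle of $H\otimes\sO_C$ of rank $w-\rho$ and
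degree $-d$. If the kernel is nonzero, it is not constant, because no nonzero section vanishes everywhere. Its
fibers then sweep out a cone of dimension $w-\rho+1$ and degree at most $d$. By B\'ezout's theorem and induction
on the dimension, an affine variety over $k$ of dimension $s$ and degree $d$ contains at most $dp^s$ points of
$\bF_p^w$. Adding up the contributions gives~\eqref{eq-count}.

\subsection{Tame zeros}
By~\ref{cocycles}, we obtain a multiplicative curve from any nonzero form in $H_0$ whose zeros all have order
less than $p$. If $p>2g-2$, every nonzero form will do. Otherwise take $m=p$. Clifford's theorem gives
$h^0(L(-pz))\leq g-(p+1)/2$, and so $\rho\geq c\geq(p-1)/2$. The bound~\eqref{eq-count} is then at most
$$
(p+1)(g-1)\,p^{\,w-(p-5)/2}.
$$
Suppose $(p+1)(g-1)<p^{(p-5)/2}$. Then this is less than $p^w$. The subvarieties we counted all contain $0$, so
they miss some nonzero element of $H_0$. This proves the first claim of part (4).

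\subsection{Simple zeros}
Now let $p>6g-6$, and take $m=2$. Suppose first that $c\geq1$. If $w=1$, the nonzero sections already have simple
zeros. If $w\geq2$, the ratio of two independent sections has degree less than $p$, so it is separable and
$\rho=2$. Then~\eqref{eq-count} is $(6g-6)p^{w-1}<p^w$. As before, some nonzero element of $H_0$ has simple zeros.

It remains to choose $\eta\in\Sigma$ with $c\geq1$. The trivial bundle has $c\geq 1$. For nontrivial $\eta$,
Riemann--Roch shows that $c=0$ exactly when $h^0(\eta^{-1}(2z))=2$ for some $z$. This means that $C$ has a
hyperelliptic involution $\sigma$ and $\eta=\sO(z-\sigma z)$.

So let $C$ be hyperelliptic. The map $C\to P$ given by $z\mapsto N(z-\sigma z)$ is $2N$ times an Abel--Jacobi
map, so it pulls $\Theta$ back to a class of degree $4gN^2$. Some translate of $\Theta$ contains the origin but
not the whole image. Hence at most $4gN^2$ points map to the origin. The Weierstrass points are among them and
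give the trivial bundle. So fewer than $4gN^2$ elements of $P[N]$ have $c=0$.

On the other hand, $N\geq6g-6$. By lemma~\ref{ordinary-twists}, we have $|\Sigma|\geq N^3\geq4gN^2$ if $g\geq3$,
and $|\Sigma|\geq N^4-2N^3\geq8N^2$ if $g=2$. So a suitable $\eta$ exists. This completes the proof of the
theorem.

\section{Remarks and applications}

\subsection{}
\label{choice}
Replacing $\chi$ by $\chi^a$, with $a\in\bZ_p^\times$, commutes with $\psi$ by~\ref{filling}. By uniqueness, the
lifted curve depends only on $T$ and the line $\bZ_p\chi$. In genus $2$, a nontrivial twist leaves only one such
line.

One cannot hope to remove all choices. A lift depending functorially on the curve alone would lift all of its
automorphisms. But for $p\geq5$ the curve $y^2=x^p-x$ has $2p(p^2-1)$ automorphisms, which exceeds the Hurwitz
bound. This curve has $p=2g+1$, so the theorem applies to it.

\subsection{}
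For an ordinary elliptic curve $E_0$ with the trivial twist, $\omega$ has no zeros and $\Gm$ acts by translation.
The quotient by $\mu_p$ is then the quotient by the canonical subgroup used in~\cite{BG1}.

The two theories are also compatible under covers. Let $k$ be algebraically closed, and let $C\to E_0$ be a tame
cover branched only over the origin, with $C$ ordinary. Mark the points over the origin, and pull back a primitive
character of $E_0$. Let $\wt{C}$ be the unique lift of the cover to a tame cover of the canonical lift
$\wt{E}_0$, branched only over the origin. The equation $f'=1+(x')^e$ shows that $\wt{C}/\mu_p$ is a tame cover
of $\wt{E}_0/\mu_p=F^*\wt{E}_0$, branched only over the origin. It lifts $C^{(p)}$, so it equals $F^*\wt{C}$. By
proposition~\ref{pointwise}, $\wt{C}$ is the canonical lift. In particular, over $\overline{\bF}_p$ these
canonical lifts are defined over number fields.

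\subsection{}
Let $\xi$ be defined over a perfect field $k$, and let $\wt{\omega}$ be the form on its canonical lift. Then
$\wt\omega$ is an eigenvector for the crystalline Frobenius:
$$
\varphi[\wt{\omega}]=p\,[\wt{\omega}]\quad\text{in }H^1_{\mathrm{dR}}(\wt{T}/W(k))=H^1_{\mathrm{cris}}(T/W(k)).
$$
Indeed, the map $\wt{U}\to\wt{U}/\mu_p\cong F^*\wt{U}$ lifts the relative Frobenius, and it pulls
$F^*\wt{\omega}$ back to $p\wt{\omega}$. So the equation holds on the formal scheme $\wt{U}$.

It remains to see that restriction to $\wt{U}$ is injective on $H^1_{\mathrm{dR}}$. Let $\wt{V}$ be an affine open
neighbourhood of the marked points. A class in the kernel is represented by the zero form on $\wt{U}$, a form on
$\wt{V}$, and a primitive $h$ of that form on $\wt{U}\cap\wt{V}$. Since $dh$ has no poles and $W(k)$ is torsion
free, $h$ has no poles. So the class is zero.

The Serre--Tate lift of an ordinary Jacobian has a basis of such eigenforms. Ours retains one of them.

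\subsection{Small primes}
\label{small-primes}
For every odd $p$ and every $g\geq2$, the curves that underlie a multiplicative curve of principal type form a
dense open set. To see this, consider the stack over $\bF_p$ of ordinary twisted curves with a nonzero element of
$\mathbb{X}/p\mathbb{X}$. It is \'etale over the moduli stack of curves, and it is nonempty by
lemma~\ref{ordinary-twists}. So it is enough to show that multiple zeros occur only in dimension less than
$3g-3$.

Consider the locus where $\omega$ has marked zeros of orders $m_1,\dots,m_r$. Repeat the proof of
proposition~\ref{tangent} with $n=1$ and $e_i=m_i+1$. This time $db_\alpha$ vanishes to order $m_i$ over $z_i$,
so after subtracting a $p$-th power, $b_\alpha$ vanishes to order $m_i+1$. Then $h'=u^p$, where $u$ vanishes to
order at least $1+\lfloor m_i/p\rfloor$. So the tangent spaces of this locus have dimension at most
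$$
g-1+\sum_i\big(1+\lfloor m_i/p\rfloor\big).
$$
Since $p$ is odd and $\sum m_i=2g-2$, this is less than $3g-3$ unless all $m_i=1$.

\subsection{Epilogue: translation surfaces}
The following is only an analogy. A complex curve with a holomorphic form is glued from pieces of the plane by
translations, with cone points at the zeros, and its relative periods are local coordinates on its stratum. A
multiplicative curve is glued in the same way with $\Gm$ in place of the plane, and $\Lambda$ records the
unit-root part of its periods. The map $\psi$ changes the surface while keeping the cone angles, much as a
diagonal matrix acts on a translation surface. In both settings, the transformation exists on the moduli space
although no morphism of curves induces it. We do not know whether every curve in odd characteristic underlies a
multiplicative curve.

\frenchspacing
\end{document}
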